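\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\newcommand{\port}[2]{\langle #1,#2\rangle}

\title{Finding all bottleneck paths from a source\\ in $O(m(\lg\lg n)^5)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{bottleneck path} in a weighted directed graph is a path whose heaviest edge is as light as possible. The weight of that edge is the saddlepoint value of a game in which one player picks a path and the other picks a cut. In a graph with $n$ vertices and $m$ edges, bottleneck paths from one source to all vertices are easy to find once the weights are sorted. Duan, Lyu, Wu, and Xie (2018) showed that sorting can be avoided, with a comparison-based algorithm of expected runtime $O(m\sqrt{\lg n})$.

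We give a comparison-based Las Vegas algorithm with expected runtime $O(m(\lg\lg n)^5)$. The gap to the trivial $\Omega(m)$ lower bound thus shrinks from a power of $\lg n$ to a power of $\lg\lg n$. The algorithm lets many weights share a single binary search. To decide which weights should share one, it explores an acyclic substitute for the graph, built on demand from small random balls.
\end{abstract}

\section{Introduction}

A saddlepoint of a two-player zero-sum game is a pair of pure strategies from which neither player wants to deviate. This property depends only on the order of the payoffs, and one may ask how much of that order an algorithm must discover. For the strict saddlepoint of an $n\times n$ matrix the answer is now known. The $O(n\lg n)$ bound of Bienstock et al.~\cite{Bienstock} stood for three decades, until Dallant, Haagensen, Jacob, Kozma, and Wild~\cite{DHJKW} showed that sorting is unnecessary, reaching $O(n\lg^* n)$ time.\footnote{We write $\lg$ for the binary logarithm and $\lg^*$ for the iterated logarithm.} Linear time followed, first with randomization~\cite{DHJKW2} and then without~\cite{Dallant}.

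We study the same question for graphs, where a much larger gap has remained. Let $G$ be a directed graph with $n$ vertices, $m\ge n-1$ edges, edge weights $w$, and a source $s$. For every vertex $t\ne s$ reachable from $s$, the duality theorem of Edmonds and Fulkerson~\cite{EF} gives
\[
d(t)\;:=\;\min_{s\text{--}t\text{ paths }P}\ \max_{e\in P}w(e)\;=\;\max_{s\text{--}t\text{ cuts }F}\ \min_{e\in F}w(e).
\]
Suppose that one player picks a path, the other picks a cut, and the payoff is the weight of the first edge of the path that lies in the cut. This game always has a saddlepoint, of value $d(t)$. Paths and cuts take over the roles of rows and columns. Indeed, if the entries of a matrix are wired into a network so that every row is a path and every column is a cut, then $d(t)$ lies between the largest column-minimum and the smallest row-maximum, which makes it a \emph{pseudo-saddlepoint} in the sense of~\cite{DHJKW}.

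For a single target $t$, Gabow and Tarjan~\cite{GT} compute $d(t)$ in $O(m\lg^* n)$ time; see also Chechik et al.~\cite{Chechik}. The \emph{single-source bottleneck path} problem (SSBP) asks for all values $d(t)$ at once. With the order of the weights reversed, it is also known as the widest path or maximum capacity path problem. Dijkstra's algorithm with Fibonacci heaps~\cite{FT} solves it in $O(m+n\lg n)$ time, sorting the values along the way. Duan, Lyu, Wu, and Xie~\cite{DLWX} obtained $O(m\sqrt{\lg n})$ expected time, and to our knowledge this is the best previous bound for sparse graphs.

The square root comes from a natural trade-off. If each pass over the graph narrows the range of every value by a factor $2^k$, then $(\lg n)/k$ passes are needed, while placing a weight among the $2^k$ subranges costs $k$ comparisons. We show that this trade-off can be avoided.

\begin{theorem}\label{thm:main}
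Given a directed graph with $n$ vertices, $m\ge n-1$ weighted edges, and a source $s$, all values $d(t)$ and a tree of optimal paths can be found in $O(m(\lg\lg n)^5)$ expected time. The algorithm is always correct and accesses the weights only through comparisons.
\end{theorem}

The algorithm sweeps once through the weights, from light to heavy, by traversing a binary search tree. As in Dijkstra's algorithm, the weights of edges leaving the explored part of the graph wait for their turn. Moving each of them down the tree would amount to sorting. Instead, we designate about $n/\lg n$ random vertices as \emph{centers}. All waiting edges that lead to the same center along sufficiently light paths descend the tree together, at the price of one. An edge that leads to no center is likely to affect only a few vertices, and these can be set aside and solved at the end.

What remains is to keep track of who reaches which center, as the meaning of ``sufficiently light'' gets stricter. This is a decremental reachability problem, and we cannot afford even one logarithmic factor for it. Our solution has two parts. First, in an acyclic graph, the search tree having depth $O(\lg n)$ allows us to maintain paths with $O(\lg\lg n)$ amortized operations on trees of polylogarithmic size. Second, a general graph can be replaced by an acyclic one, constructed while it is being searched. The point is that an unsuccessful search for a center at one distance scale indicates that a ball of the next scale is small, and a small ball is cheap to make acyclic.

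We have not tried to optimize the exponent $5$. We do not know whether SSBP can be solved in linear time, nor whether a bound like that of Theorem~\ref{thm:main} holds deterministically.

We collect notation and tools in \S\,\ref{sec:prelim}, and describe the sweep in \S\,\ref{sec:base}. The two parts above are developed in \S\,\ref{sec:sched} and \S\,\ref{sec:boot}, and \S\,\ref{sec:time} completes the proof of Theorem~\ref{thm:main}.

\paragraph*{Further related work.}
The sorting barrier has also been broken for directed shortest paths~\cite{DMMSY,DMSY}; the bounds in these papers are at least $m\sqrt{\lg n}$. Bottleneck paths reduce to \emph{deterministic graphical games}~\cite{AHMS,Gorbachev}. Our method does not extend to these games in any way that we know of.

Several of our ingredients are adapted from earlier work. Sorting only a sample of the weights and locating the others lazily is done in~\cite{Chechik,DLWX}. Lemma~\ref{lem:unfold} uses Tarjan's recursion for hierarchies of strong components~\cite{Tarjan}. Advancing and retreating in an acyclic graph with dynamic trees, and capping the size of these trees, come from flow algorithms~\cite{ST,GoT}. Our accounting with logarithms of gaps resembles the analysis of segment merging~\cite{FaT}. Balls of geometrically distributed radius are a standard tool for low-diameter decompositions, also in directed graphs~\cite{BNW}. Ball growing is used for decremental reachability in~\cite{BPW}, and representing directed graphs by acyclic ones is studied in~\cite{AHW}.

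\section{Preliminaries}\label{sec:prelim}

We work on a RAM with $O(\lg n)$-bit words and random bits, where two weights can be compared in constant time. An \emph{$x$-path} is a walk, possibly without edges, all of whose weights are at most $x$. The words \emph{length} and \emph{distance} always refer to numbers of edges.

We first simplify the input in linear time. Delete the vertices unreachable from $s$. Replace every vertex by a directed cycle with one vertex for each incident edge, and add a new source with a single edge into the cycle of the old one. All new edges are lighter than the original ones, and ties are broken by edge index. This preserves the bottleneck values. From now on, $G$ is the resulting graph, $s$ is its source, $d(s)=-\infty$, and $n$ is its number of vertices. Thus $G$ has bounded degree and distinct weights, and we aim for a runtime of $O(n\lambda^5)$, where
\[
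\lambda=\lceil\lg\lg n\rceil,\qquad\text{and we also set}\qquad \Lambda=4^{\lambda}\in\Theta(\lg^2 n).
\]
We assume that $n$ is larger than a suitable constant. It suffices to compute the values: a search from $s$ along the edges $(a,b)$ with $\max\{d(a),w(a,b)\}=d(b)$ then gives a tree of optimal paths.

\paragraph*{The search tree and the centers.}
Sample each weight independently with probability $2^{-\lambda}$, and sort the sample, in $O(n)$ expected time. The sample divides $(-\infty,\infty]$ into half-open intervals. With probability $1-O(1/n)$, each of them contains $O(\lg^2 n)$ weights. Build a balanced binary tree with these intervals as leaves, and let $T\in\Theta(\lg n)$ be a fixed upper bound on its depth. We reserve the word \emph{node} for this tree, and identify a node $J$ with the union $(\lo(J),\hi(J)]$ of the leaves below it. Every node counts as its own ancestor.

Let $V_J=\{v: d(v)\in J\}$, and let $G_J$ be the graph on $V_J$ formed by the edges of weight at most $\hi(J)$. The algorithm does not know these graphs. Note that they depend only on the input and on the sample.

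Independently of the sample, each vertex becomes a \emph{center} with probability $2^{-\lambda}$, independently of the other vertices.

We visit the nodes in preorder, left child first; the visit of a node ends before those of its children begin. A node $J'$ is \emph{to the left} of $J$ if $\hi(J')\le\lo(J)$.

\begin{observation}\label{obs:order}
A node visited no later than $J$ is an ancestor of $J$ or is to the left of $J$.
\end{observation}

During the visit of $J$, the unvisited right children of proper ancestors of $J$ are called \emph{upcoming}. They partition $(\hi(J),\infty]$. Keeping them in a stack, we can find the one containing a given weight by binary search, in $O(\lg T)=O(\lambda)$ time.

\paragraph*{Dynamic trees.}
We use top trees~\cite{top}. They maintain a forest with weighted vertices and edges, and support each of the following in $O(\lg k)$ worst-case time on trees with at most $k$ vertices: linking two trees; cutting an edge; changing a weight; finding a minimum or maximum weight on a path or in a tree; finding the vertex at a given distance along a path; and finding the size or a centroid of a tree.

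\paragraph*{Unfolding a small graph.}
At the cost of a logarithmic factor in size, the cycles of a graph can be eliminated for all thresholds simultaneously. We will apply this only to graphs of size $O(\Lambda)$.

\begin{lemma}\label{lem:unfold}
Given a weighted directed graph $K$ with $k$ vertices and edges in total, we can build in $O(k\lg(k+1))$ time a weighted acyclic graph $U(K)$ of bounded in-degree, with the following properties. Each vertex $z$ of $U(K)$ represents a set $C(z)$ of vertices of $K$. Each vertex $v$ of $K$ has two \emph{terminals} $v^{\tin}$ and $v^{\tout}$ in $U(K)$, both representing $\{v\}$. For every $x$:
\begin{itemize}
\item[\emph{U1.}] If there is an $x$-path from $u^{\tin}$ to $z$, then $K$ has an $x$-path from $u$ to each vertex of $C(z)$.
\item[\emph{U2.}] For every $x$-path $Q$ from $u$ to $v$ in $K$, there is an $x$-path from $u^{\tin}$ to $v^{\tout}$ such that $C(z)$ meets $Q$ for each of its vertices $z$.
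\end{itemize}
\end{lemma}

\begin{proof}
The sets $C(z)$ serve only the analysis and are not stored. Edges whose weight is not specified have weight $-\infty$. We allow parallel edges and recurse on the number $h$ of distinct weights. An isolated vertex $v$ gets just the edge $v^{\tin}\to v^{\tout}$ and takes no further part in the construction.

Suppose $h=1$, and let $y$ be the only weight. Take the graph of strong components of $K$, each component representing its own vertex set. For each vertex $v$, in a component $X$, add the edges $v^{\tin}\to v^{\tout}$ and $X\to v^{\tout}$, and the edge $v^{\tin}\to X$ of weight $y$. The result is acyclic and satisfies U1 and U2.

Suppose $h\ge2$. Let $y$ be the $(\lfloor h/2\rfloor+1)$-st smallest weight, call the edges of smaller weight \emph{light}, and compute the strong components of the graph of light edges. Let $K_0$ consist of all vertices and the light edges inside components. Obtain $K_1$ from $K$ by contracting the components, deleting loops, and raising all weights below $y$ to $y$. Take disjoint copies of $U(K_0)$ and $U(K_1)$, marking their terminals with subscripts $0$ and $1$. A vertex of $U(K_1)$ now represents the union of its components. For each vertex $v$, in a component $X$, add new terminals and the edges
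\[
v^{\tin}\to v_0^{\tin},\qquad v_0^{\tout}\to v^{\tout},\qquad v^{\tin}\xrightarrow{\;y\;}X_1^{\tin},\qquad X_1^{\tout}\to v^{\tout}.
\]
Finally, for each light edge $(a,b)$ between different components, add $a_0^{\tout}\to b_0^{\tin}$ with weight $w(a,b)$.

A cycle would have to use edges of this last kind, joined by paths in $U(K_0)$. By U1, each such path ends in the component in which it starts. We would get a closed walk of light edges through different components, which is impossible. Property U1 follows by induction: a path through $U(K_0)$ is a concatenation of paths covered by the induction and of edges of $K$, and an $x$-path can enter $U(K_1)$ only if $x\ge y$, in which case each component is strongly connected by $x$-paths. For U2, if all edges of $Q$ are light, we route its maximal subwalks inside components through $U(K_0)$. Otherwise $x\ge y$, and we route the image of $Q$ in $K_1$ through $U(K_1)$.

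The weights are sorted once. The recursion has depth $O(\lg(k+1))$, and each edge is passed to at most one subcall. A call with $e$ edges costs $O(e)$, including the treatment of the vertices that are isolated in its subcalls. This gives the time bound. At the end, we expand each vertex $z$ of large in-degree into a binary in-tree whose vertices all represent $C(z)$.
\end{proof}

\section{A baseline algorithm}\label{sec:base}

While traversing the search tree, we remove the vertices of $G$ in sets called \emph{pieces}. Whenever a piece is removed, we issue a \emph{token} for each edge $(a,b)$ from the piece to a remaining vertex. The token has \emph{key} $w(a,b)$ and \emph{target} $b$. Before the traversal starts, we remove $s$ and issue the token of its only edge.

Tokens are handed to a \emph{scheduler}, which returns each of them exactly once, in one of two ways. It may \emph{reject} the token during the visit of any node that contains its key. Otherwise it \emph{delivers} the token at the end of the visit of the leaf that contains its key. During the visit of $J$ we act as follows.

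\begin{itemize}
\item Suppose that a token with target $u$ is rejected. If $u$ is already removed, discard the token. Otherwise, run a breadth-first search from $u$ along $\hi(J)$-paths in the remaining graph, stopping if $\Lambda+1$ vertices are found. If there are at most $\Lambda$ vertices and none is a center, remove them as a \emph{small piece}. If not, the rejection has \emph{failed}: we find the leaf containing the key in $O(\lg n)$ time and deliver the token there ourselves.
\item If $J$ is a leaf, then at the end of its visit take the remaining targets of all tokens delivered at $J$. Remove everything reachable from them along $\hi(J)$-paths in the remaining graph, as one \emph{leaf piece}.
\end{itemize}

In both cases, the newly issued tokens have keys greater than $\hi(J)$, so these keys lie in upcoming nodes.

\begin{lemma}\label{lem:sweep}
With any scheduler, the following properties hold.
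\begin{itemize}
\item[\emph{P1.}] If a token is issued for $(a,b)$, then $d(a)<w(a,b)$, and hence $d(b)\le w(a,b)$.
\item[\emph{P2.}] A piece removed during the visit of $J$ is contained in $V_J$.
\item[\emph{P3.}] After the visit of a leaf $J$, all vertices $v$ with $d(v)\le\hi(J)$ have been removed.
\item[\emph{P4.}] During the visit of $J$, and before the removal of its leaf piece if it has one, no vertex on a path of $G_J$ that ends at a center has been removed.
\end{itemize}
\end{lemma}

\begin{proof}
We prove P1--P3 by induction over time. A vertex $v$ removed at $J$ has $d(v)>\lo(J)$, by P3 for the last leaf to the left of $J$ (trivially if there is none). It is reached by a $\hi(J)$-path from the target of a token with key in $J$, so $d(v)\le\hi(J)$ by P1. This gives P2, and also P1 for the new tokens, whose keys exceed $\hi(J)$.

If P3 were false, some $\hi(J)$-path from $s$ would contain an edge $(a,b)$ with $a$ removed and $b$ remaining. A token was issued for this edge. Its key is at most $\hi(J)$, so it has by now been rejected without failure or delivered. In either case $b$ has been removed, a contradiction.

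For P4, consider the first piece that meets such a path, and let $J'$ be the node at which it was removed. By P2 and Observation~\ref{obs:order}, $J'$ is an ancestor of $J$, so the piece is small. Just before its removal the path was an intact $\hi(J')$-path. The piece therefore contains the center at the end of the path, which is impossible.
\end{proof}

\begin{lemma}\label{lem:finish}
After the traversal, all values $d(v)$ can be computed in $O(n\lambda)$ expected time.
\end{lemma}

\begin{proof}
By P3, every vertex other than $s$ lies in a piece. Process the pieces in reverse order of removal. For an edge $(a,b)$ entering the current piece, we know $\max\{d(a),w(a,b)\}$: if $a$ was removed earlier, it equals $w(a,b)$ by P1, and otherwise $d(a)$ has been computed. With these quantities as initial labels, Dijkstra's algorithm finds the values inside the piece.

In a small piece, each heap operation takes $O(\lg\Lambda)=O(\lambda)$ time. In the piece of a leaf $J$ we may ignore labels above $\hi(J)$, by P2. All other labels are weights in $J$, as they are upper bounds on values in $J$. We keep them in a balanced search tree with one bucket per distinct label. Each operation takes $O(\lambda)$ time if all leaves contain $O(\lg^2n)$ weights. In the opposite event, of probability $O(1/n)$, it takes $O(\lg n)$ time.
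\end{proof}

A scheduler that locates each key by binary search now gives an $O(n\lg n)$ algorithm. Our task is to design a faster scheduler whose rejections rarely fail.

\section{Scheduling along an acyclic graph}\label{sec:sched}

The scheduler is guided by a weighted acyclic graph $H$ of bounded in-degree, which we specify in \S\,\ref{sec:boot}. Each token is a vertex of $H$ with no incoming edge and one outgoing edge, of weight $-\infty$. Some of the other vertices are \emph{anchors}. The outgoing edges of a vertex are revealed one at a time, at the request of the scheduler. The idea is to connect tokens to anchors, and to move all tokens connected to the same anchor down the search tree together.

\paragraph*{Groups.}
A vertex of $H$ is first \emph{new}, then \emph{live}, and finally \emph{dead}. A live vertex has at most one \emph{pointer}, namely its most recently revealed edge, until that edge is \emph{discarded}. A discarded edge is never used again, although we still regard it as part of $H$. Anchors have no pointers.

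Some pointers are \emph{solid}. They partition the live vertices into trees called \emph{groups}, each directed towards its root. A solid pointer may be made \emph{dashed}, which splits its group, and may later become solid again. Groups have at most $\Lambda$ vertices (momentarily, $2\Lambda$) and are stored as top trees, so a tree operation takes $O(\lambda)$ time.

Each group is either \emph{active} at the current node or \emph{parked} at a node not yet visited. When a group is split, both parts inherit its status. A newly issued token forms a group of its own, parked at the upcoming node containing its key; the first token is parked at the root of the search tree. The visit of a node $J$ starts by activating the groups parked at $J$, and continues in two phases.

\paragraph*{First phase: advancing.}
While some active group has a root $z$ that is not an anchor, we apply the first of the following rules that fits.

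\begin{enumerate}
\item If $z$ has no pointer, request its next edge, which becomes its pointer. If there is none, $z$ dies and the solid pointers into $z$ are discarded. A token that dies in this way is rejected.
\item Let $z\to z'$ be the pointer of $z$. If its weight exceeds $\hi(J)$ or $z'$ is dead, discard it.
\item If $z'$ is new or active, make the pointer solid. The resulting group is active.
\item Now $z'$ is in a parked group. If the path from $z'$ to the root of that group has a pointer of weight greater than $\hi(J)$, discard the first one. Let $\pi$ be the path from $z'$ to the root of its present group. Make dashed all solid pointers that enter $\pi$ from outside, so that $\pi$ becomes a group. Activate $\pi$ and make $z\to z'$ solid. We call this step a \emph{steal}.
\end{enumerate}

After revealing a pointer we continue with the same root, and after a steal we continue with the last vertex of $\pi$, unless it is an anchor. Otherwise the order is arbitrary.

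Whenever rule 3 or 4 creates a group of more than $\Lambda$ vertices, we discard the pointer between its centroid and the largest branch of the centroid, and \emph{promote} the tail of this pointer to an anchor. Since degrees are bounded, both parts have $\Omega(\Lambda)$ vertices. A constant number of such splits restores the size limit.

\paragraph*{Second phase: splitting.}
If $J$ is a leaf, the active tokens are delivered and all active vertices die. Otherwise, let $x$ be the upper end of the left child of $J$. A token is \emph{low} if its key is at most $x$, and a pointer is \emph{heavy} if its weight exceeds $x$. We treat each active group as follows.

\begin{enumerate}
\item[(a)] If it has no low token, park it at the right child of $J$.
\item[(b)] If all its leaves are low tokens and it has no heavy pointer, park it at the left child of $J$.
\item[(c)] Otherwise, let $z$ be a leaf that is not a low token, or the tail of a heavy pointer. Let $z'$ be the first vertex on the path from $z$ to the root whose subtree contains a low token, and let $\tau$ be such a token. If the path from $\tau$ to the root has a heavy pointer, discard the first one. If not, then $z'\ne z$, and we make dashed the pointer by which the path from $z$ enters $z'$. In both cases, treat the two parts recursively.
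\end{enumerate}

Step (c) never cuts an $x$-path of solid pointers that starts at a low token. Hence the tail of a pointer discarded in (c) ends up at the left child. If a pointer is made dashed in (c), its head ends up at the left child and its tail at the right child.

A vertex parked at a child of $J$ is next activated at a proper descendant of $J$. Thus, the nodes at which a given vertex is active lie on one root-to-leaf path. Moreover, a vertex active at $J$ is dead once all descendants of $J$ have been visited. Tokens are leaves of their groups and are never stolen, so by (a) and (b) they are active only at nodes containing their keys. We therefore have a scheduler in the sense of \S\,\ref{sec:base}.

\begin{lemma}\label{lem:sched}
The scheduler has the following properties.
\begin{itemize}
\item[\emph{S1.}] If $z$ is active at $J$, then $H$ has a $\hi(J)$-path to $z$ from a token of key at most $\hi(J)$.
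\item[\emph{S2.}] Suppose that, at some moment in the first phase at $J$, the vertex $z$ is dead and has never been active at a node to the left of $J$. Then $z$ is not an anchor, all its outgoing edges have been revealed, and those of weight at most $\hi(J)$ have dead heads.
\end{itemize}
\end{lemma}

\begin{proof}
Property S1 holds for a token when it is first activated, and it is preserved by rules 3 and 4. It carries over to the right child of $J$, which has the same upper end, and to the left child, by the condition in (b).

In S2, the vertex $z$ did not die in the second phase at a leaf, so it died by rule 1. Hence it is not an anchor, and all its edges were revealed and discarded. An edge of such a vertex is discarded only if its head is dead, or if its weight exceeds $\hi(J')$ for a node $J'$ at which $z$ is active. By Observation~\ref{obs:order}, $J'$ is an ancestor of $J$, so $\hi(J')\ge\hi(J)$.
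\end{proof}

The usual analysis of dynamic trees would allow $\Theta(\lg n)$ steals per edge, because solid and dashed pointers together may form huge trees. We obtain a better bound by measuring differences of depths in the search tree, in place of subtree sizes.

\begin{lemma}\label{lem:cost}
Suppose that in the end $H$ has $N$ vertices and edges, and $S$ anchors other than the promoted ones. Apart from the cost of revealing $H$, the scheduler takes $O(n+N\lambda^2+ST\lambda)$ time.
\end{lemma}

\begin{proof}
\emph{Runs.} When a pointer is made dashed, its tail is parked at the right child of some node, and its head is active, or is about to be, in the left subtree of that node. If the tail stays parked until that right child is visited, the head is dead by then. So a dashed pointer can become solid again only immediately after a steal of its tail. The applications of rules 3 and 4 can therefore be divided into at most $N$ \emph{runs}. Each run starts with a freshly revealed pointer, and consists of zero or more consecutive steals, followed by at most one application of rule 3.

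\emph{Dashed pointers.} Let the \emph{excess} be the sum of $\max\{0,k(z)-1\}$ over all vertices $z$, where $k(z)$ is the number of solid pointers into $z$. Only rule 3 increases the excess, by at most one. Making a pointer dashed in (c) decreases it, as $\tau$ enters $z'$ through another solid pointer. The same holds in a steal, except for the last pointer into $z'$ that is made dashed, if there is one; call that pointer \emph{special}. Hence there are at most $N$ occasions on which a non-special pointer is made dashed.

\emph{Steals.} The \emph{stamp} of a vertex is the depth of the last node at which it was active. Stamps only increase, and they are equal within a group. When a pointer is made dashed, let $\gamma\in[1,T]$ be the stamp of its head minus the stamp of its tail, taken after the imminent activation of the head. The pointer holds a credit of $\lg(T/\gamma)\in[0,\lg T]$ for as long as it stays dashed.

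Consider a run with $r\ge1$ steals at a node of depth $\ell$. Let $\ell-g_j$ be the stamp of the group entered by the $j$-th steal, before that steal; then $1\le g_j\le T$. The special pointer of this steal receives credit $\lg(T/g_j)$. For $j\ge2$, the steal uses a dashed pointer whose tail had stamp $\ell-g_{j-1}$ from the time it was made dashed until the previous steal. For this pointer $1\le\gamma\le g_{j-1}-g_j$. The credit given to the special pointer, minus the credit released, is thus at most
\[
\lg\frac{g_{j-1}-g_j}{g_j}\;\le\;2\lg\frac{g_{j-1}}{g_j}-2,
\]
where we used $4g_j(g_{j-1}-g_j)\le g_{j-1}^2$. These bounds telescope. Including its first steal, and leaving aside non-special pointers, the run changes the total credit by at most $3\lg T-2(r-1)$. Non-special pointers receive at most $N\lg T$ credit overall. The total credit starts at zero and is never negative, so there are at most $N+2N\lg T\in O(N\lambda)$ steals.

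\emph{Promotions.} During a first phase, an active group rooted at an anchor loses vertices only through centroid splits, which leave it with $\Omega(\Lambda)$ vertices. So at the end of the phase, every anchor promoted in it is the root of its own active group of $\Omega(\Lambda)$ vertices. Each vertex is active at no more than $T+1$ nodes, so there are $O(NT/\Lambda)$ promotions. The number of pairs of an anchor and a node at which it is active is therefore $O(ST+NT^2/\Lambda)=O(ST+N)$.

\emph{Total time.} Rules 1--3 are applied $O(N)$ times, with $O(1)$ tree operations each. A steal takes $O(1)$ tree operations, plus $O(1)$ for each pointer it makes dashed; we find these pointers at $z'$ and by maximizing $k(\cdot)$ along $\pi$. Locating the first pointer above a threshold on a path, or the vertex $z'$ in (c), takes $O(\lambda)$ tree operations by binary search (a subtree is queried by cutting it off temporarily). These searches are needed only $O(N)$ times, since each is followed by discarding an edge or by making a non-special pointer dashed. A group activated at the start of a visit has an anchor as its root, or else a rule is applied to its root. A second phase examines one group per active anchor, and two more per application of (c). Finally, each vertex dies at most once. Altogether we perform $O(N\lambda+ST)$ tree operations, and spend $O(n)$ time on traversing the search tree.
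\end{proof}

\section{Bootstrapping an acyclic graph}\label{sec:boot}

We now define $H$. It should offer a route to an anchor whenever $G_J$ has a path of length at most $\Lambda$ to a center. Stacking $\Lambda$ copies of $G$ would achieve this, but is far too expensive. We use only $O(\lambda^2)$ layers, and let the higher ones cover long stretches of a path at once.

Let $q=512\lambda$ and $L=(2\lambda+1)q$. For $0\le i\le2\lambda$, \emph{block} $i$ consists of the layers $iq+1,\dots,(i+1)q$. It is responsible for paths of length up to $r_i=2^{i-1}q$. Note that $r_{2\lambda}\ge\Lambda$.

\paragraph*{Ports.}
For each vertex $v$ of $G$ and each $0\le j\le L$, the graph $H$ has a \emph{port} $\port vj$, representing the set $\{v\}$. The edge of a token with target $v$ leads to $\port vL$. All ports of centers are anchors. Ports in layer $0$ have no outgoing edges. For any other port $\port vj$, the first edge leads to $\port v{j-1}$. As before, unspecified weights are $-\infty$.

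If $j$ is in block $0$, the first edge is followed by an edge to $\port{v'}{j-1}$, of weight $w(v,v')$, for each edge $(v,v')$ of $G$.

If $j$ is in a block $i\ge1$, the port has at most one further edge. To define it, we maintain for layer $j$ a family of disjoint vertex sets of $G$, called \emph{clusters}, which is initially empty. Suppose that the second edge of $\port vj$ is requested during the visit of $J$. If $v$ has been removed from $G$, there is no such edge. Otherwise, if $v$ is not yet in a cluster of layer $j$, we first create one as follows.

\paragraph*{Clusters.}
The \emph{search graph} consists of the remaining vertices of $G$ that are in no cluster of layer $j$, and the edges among them of weight at most $\hi(J)$. Draw a fresh integer radius $R\ge0$ with
\[
\Pr[R\ge r]=(1-p_i)^r,\qquad p_i=2^{-i-4}.
\]
Run a breadth-first search from $v$ in the search graph, up to distance $R$. (The radius is generated lazily, with one biased coin per level.) If this ball has at most $\Lambda$ vertices, it becomes a \emph{regular} cluster, and the edges of the search graph that leave it are said to be \emph{severed} in layer $j$. Otherwise we stop early, the first $\Lambda$ vertices found form a \emph{truncated} cluster, and no edge is called severed.

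For a new regular cluster $K$, we add to $H$ the graph $U(G[K])$ of Lemma~\ref{lem:unfold}. Each terminal $a^{\tout}$ gets an edge to $\port a{j-1}$. It also gets an edge to $\port bj$, of weight $w(a,b)$, for each edge $(a,b)$ of $G$ with $b$ in an \emph{older} cluster of layer $j$.

If the cluster of $v$ is regular, the second edge of $\port vj$ leads to the terminal $v^{\tin}$ of that cluster. If it is truncated, the edge leads to a new anchor, representing $\{v\}$.

\medskip
The graph $H$ is acyclic: no edge leads to a higher layer, and within a layer one can leave the unfolding of a cluster only for an older cluster. Its in-degrees are bounded. In each layer the clusters are disjoint and have at most $\Lambda$ vertices each. Hence $H$ has size $O(nL\lambda)=O(n\lambda^3)$, and it is revealed within the same time bound.

\begin{observation}\label{obs:rep}
If a vertex $z$ of $H$ is active at $J$, then $d(v)\le\hi(J)$ for every $v$ in the set that $z$ represents. In particular, if this set meets $V_J$, then $z$ is never active to the left of $J$.
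\end{observation}

\begin{proof}
Follow the path given by S1. The claim holds for its first port by P1. It is preserved inside an unfolding by U1. Every other edge of $H$ either keeps the represented vertex or follows an edge of $G$ of the same weight.
\end{proof}

Thus S2 applies to every dead vertex whose set meets $V_J$. We use this to show that death propagates forward along the paths of $G_J$.

\begin{lemma}\label{lem:step}
Consider a moment in the first phase at $J$. Let $P$ be a path in $G_J$ ending at a center, let $Q$ be a subpath of $P$ from $v$ to $v'$, and suppose that $\port vj$ is dead. Then $v$ is not a center, and if $j\ge1$, then $\port v{j-1}$ is dead. Moreover, $\port{v'}{j-1}$ is dead in each of the following cases:
\begin{itemize}
\item $j$ is in block $0$ and $Q$ is a single edge;
\item $j$ is in a higher block and no edge of $Q$ has been severed in layer $j$.
\end{itemize}
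\end{lemma}

\begin{proof}
All claims except the last follow directly from S2. For the last one we use induction on the length of $Q$. By P4, no vertex of $P$ has been removed. By S2, the second edge of $\port vj$ has been revealed and has a dead head, which (again by S2) is not an anchor. So $v$ lies in a regular cluster $K$ of layer $j$, and $v^{\tin}$ is dead.

Let $a$ be the last vertex of the longest prefix of $Q$ that stays in $K$. Applying S2 along the path that U2 provides for this prefix, we see that $a^{\tout}$ is dead. If the prefix is all of $Q$, then $\port{v'}{j-1}$ is dead.

Otherwise let $(a,b)$ be the next edge of $Q$, and let $J'$ be the node at which $K$ was created. The vertices of $K$ were reached by $\hi(J')$-paths from a vertex with an active port, so $d(a)\le\hi(J')$ by Observation~\ref{obs:rep}. Hence $J'$ is an ancestor of $J$, and $w(a,b)\le\hi(J')$. Since $(a,b)$ was not severed, $b$ was not in the search graph, so it lies in an older cluster. Then $H$ has the edge $a^{\tout}\to\port bj$, its head is dead, and induction applies to the rest of $Q$.
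\end{proof}

The places where clusters are created depend on earlier radii in an intricate way. This does no harm, because every radius is drawn afresh.

\begin{lemma}\label{lem:sever}
Fix the sample and the centers. Let $j_1,\dots,j_k$ be distinct layers of a block $i\ge1$, and let $e_1,\dots,e_k$ be edges of $G$. The probability that $e_h$ is severed in layer $j_h$ for every $h$ is at most $p_i^k$.
\end{lemma}

\begin{proof}
Let $X_h=p_i$ as long as the tail of $e_h$ is in no cluster of layer $j_h$. Afterwards, let $X_h=1$ if $e_h$ was severed in that layer, and $X_h=0$ otherwise. Consider the creation of a cluster in layer $j_h$ while $X_h=p_i$, conditioned on the entire past. The edge $e_h$ can be severed only if its tail is at some finite distance $r$ in the search graph, the ball of radius $r$ has at most $\Lambda$ vertices, and $R=r$. When the first two conditions hold, the tail joins the cluster, truncated or not, whenever $R\ge r$. Since $\Pr[R=r]=p_i\Pr[R\ge r]$, we get
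\[
\Pr[e_h\text{ is severed}]\;\le\;p_i\cdot\Pr[\text{the tail of }e_h\text{ joins the cluster}].
\]
So $X_h$ does not increase in expectation, while the other variables do not change. The product $X_1\cdots X_k$ is therefore a supermartingale, over at most $nL$ steps, with initial value $p_i^k$. It is nonnegative, and ends at $1$ in the event in question.
\end{proof}

\begin{lemma}\label{lem:block}
Fix the sample and the centers. Suppose that $G_J$ has a path of length at most $r_i$ from $u$ to a center, and let $(i+1)q\le j\le L$. The probability that $\port uj$ is dead at some moment in the first phase at $J$ is at most $2^{-q}$.
\end{lemma}

\begin{proof}
Fix such a path $P$, and suppose that $\port uj$ is dead. By Lemma~\ref{lem:step}, so is $\port u{(i+1)q}$. If $i=0$, we follow $P$ at one edge per layer and arrive at a dead port of a center, contradicting Lemma~\ref{lem:step}.

Let $i\ge1$. Divide $P$ in advance into at most $q/2$ segments of at most $2^i$ edges each. Go down the $q$ layers of block $i$, starting with the first segment. If no edge of the current segment has been severed in the current layer, pass to the next segment; otherwise \emph{stall}. By Lemma~\ref{lem:step} we are always at a dead port, so we never reach the end of $P$. Hence we stall in at least $q/2$ layers.

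There are at most $2^q$ possibilities for the set of these layers, and this set determines the segment at which we stall in each of them. By Lemma~\ref{lem:sever} and a union bound over the choice of one edge per stall, each possibility has probability at most $(2^ip_i)^{q/2}=4^{-q}$. The claim follows.
\end{proof}

\section{Overall runtime}\label{sec:time}

The full algorithm is that of \S\,\ref{sec:base}, with the scheduler of \S\,\ref{sec:sched} running on the graph of \S\,\ref{sec:boot}. Two costs remain to be bounded: failed rejections, which need a binary search, and truncated clusters, which add anchors.

\begin{lemma}\label{lem:fail}
The expected total number of failed rejections and truncated clusters is $O(nTL\cdot2^{-8\lambda})$.
\end{lemma}

\begin{proof}
Fix the sample. Each of these events arises from a search that starts at a remaining vertex $u$, in the first phase at some node $J$. We have $d(u)\le\hi(J)$, by P1 for a rejection and by Observation~\ref{obs:rep} for a cluster. By P3, all remaining vertices have values above $\lo(J)$. So $u\in V_J$, and the search stays inside $G_J$. There are at most $n(T+1)$ pairs $(u,J)$ with $u\in V_J$; we fix one.

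Call the pair \emph{unlucky} if $u$ reaches more than $\Lambda$ vertices in $G_J$ and none of the $\Lambda+1$ nearest ones (with ties broken by index) is a center. As $G_J$ does not depend on the centers, this has probability at most $(1-2^{-\lambda})^{\Lambda}\le e^{-2^\lambda}\le2^{-8\lambda}$. Now also fix the centers, so that the pair is not unlucky. Let $\delta$ be the distance in $G_J$ from $u$ to the nearest center, possibly infinite.

Suppose that the rejection at $J$ of a token with target $u$ fails. The search found a center or $\Lambda+1$ vertices within distance $\Lambda$, so $\delta\le\Lambda\le r_{2\lambda}$. The edge of the token has weight $-\infty$, so it was discarded because $\port uL$ is dead. By Lemma~\ref{lem:block}, this has probability at most $2^{-q}$.

Suppose that the cluster created from $u$ at $J$, in a layer $j$ of block $i\ge1$, is truncated. Then more than $\Lambda$ vertices are within distance $R$ of $u$ in $G_J$, so $R\ge\delta$. We distinguish two cases.

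Case 1: $\delta>r_{i-1}$. At most one radius is drawn for the port $\port uj$, and
\[
\Pr[R\ge\delta]\le e^{-p_ir_{i-1}}=e^{-q/64}\le2^{-8\lambda}.
\]

Case 2: $\delta\le r_{i-1}$. The second edge of $\port uj$ is requested only after the first one has been discarded, so $\port u{j-1}$ is dead. Since $j-1\ge iq$, Lemma~\ref{lem:block} for block $i-1$ bounds the probability by $2^{-q}\le2^{-8\lambda}$.

Only $O(1)$ tokens have target $u$. Summing over these tokens, the layers, and the pairs $(u,J)$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:sweep} and~\ref{lem:finish}, the output is correct for all random choices.

Recall that $T\in\Theta(2^\lambda)$, $\Lambda=4^\lambda$, and $L\in O(\lambda^2)$. Removing the pieces, issuing and parking the tokens, and computing the values at the end take $O(n\lambda)$ expected time. A failed rejection costs $O(\Lambda+\lg n)$, so by Lemma~\ref{lem:fail} all of them together take $O(n)$ expected time. The graph $H$ has size $N\in O(n\lambda^3)$ and is revealed in $O(n\lambda^3)$ time.

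Apart from the promoted ones, the anchors are the ports of centers and at most $\Lambda$ vertices for each truncated cluster. Their expected number is
\[
\mathbb{E}[S]\;\le\;n(L+1)2^{-\lambda}+O(\Lambda\cdot nTL\cdot2^{-8\lambda})\;\in\;O(nL\cdot2^{-\lambda}).
\]
The bound of Lemma~\ref{lem:cost} holds for every execution, so the scheduler takes expected time
\[
O\bigl(n+N\lambda^2+\mathbb{E}[S]\cdot T\lambda\bigr)=O(n\lambda^5).
\]
Here $n$ is the number of vertices after the simplification of \S\,\ref{sec:prelim}. It is linear in the number of edges of the input, and thus at most quadratic in its number of vertices (among parallel edges we need only keep the lightest). The theorem follows.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{top} S.~Alstrup, J.~Holm, K.~de Lichtenberg, and M.~Thorup. Maintaining information in fully dynamic trees with top trees. \emph{ACM Trans. Algorithms}, 1(2):243--264, 2005.

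\bibitem{AHMS} D.~Andersson, K.~A. Hansen, P.~B. Miltersen, and T.~B. S{\o}rensen. Deterministic graphical games revisited. \emph{J. Logic Comput.}, 22(2):165--178, 2012.

\bibitem{AHW} S.~Assadi, G.~Hoppenworth, and N.~Wein. Covering approximate shortest paths with DAGs. In \emph{STOC}, 2025.

\bibitem{BNW} A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. In \emph{FOCS}, 2022.

\bibitem{BPW} A.~Bernstein, M.~Probst, and C.~Wulff-Nilsen. Decremental strongly-connected components and single-source reachability in near-linear time. In \emph{STOC}, 2019.

\bibitem{Bienstock} D.~Bienstock, F.~Chung, M.~L. Fredman, A.~A. Sch\"affer, P.~W. Shor, and S.~Suri. A note on finding a strict saddlepoint. \emph{Amer. Math. Monthly}, 98(5):418--419, 1991.

\bibitem{Chechik} S.~Chechik, H.~Kaplan, M.~Thorup, O.~Zamir, and U.~Zwick. Bottleneck paths and trees and deterministic graphical games. In \emph{STACS}, 27:1--27:13, 2016.

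\bibitem{Dallant} J.~Dallant. An optimal deterministic algorithm for finding a strict saddlepoint. arXiv:2607.22312, 2026.

\bibitem{DHJKW} J.~Dallant, F.~Haagensen, R.~Jacob, L.~Kozma, and S.~Wild. Finding the saddlepoint faster than sorting. arXiv:2310.16801, 2023.

\bibitem{DHJKW2} J.~Dallant, F.~Haagensen, R.~Jacob, L.~Kozma, and S.~Wild. An optimal randomized algorithm for finding the saddlepoint. arXiv:2401.06512, 2024.

\bibitem{DLWX} R.~Duan, K.~Lyu, H.~Wu, and Y.~Xie. Single-source bottleneck path algorithm faster than sorting for sparse graphs. arXiv:1808.10658, 2018.

\bibitem{DMMSY} R.~Duan, J.~Mao, X.~Mao, X.~Shu, and L.~Yin. Breaking the sorting barrier for directed single-source shortest paths. In \emph{STOC}, 2025. arXiv:2504.17033.

\bibitem{DMSY} R.~Duan, X.~Mao, X.~Shu, and L.~Yin. A faster directed single-source shortest path algorithm. arXiv:2602.07868, 2026.

\bibitem{EF} J.~Edmonds and D.~R. Fulkerson. Bottleneck extrema. \emph{J. Combin. Theory}, 8(3):299--306, 1970.

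\bibitem{FaT} M.~Farach and M.~Thorup. String matching in Lempel--Ziv compressed strings. \emph{Algorithmica}, 20(4):388--404, 1998.

\bibitem{FT} M.~L. Fredman and R.~E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. \emph{J. ACM}, 34(3):596--615, 1987.

\bibitem{GT} H.~N. Gabow and R.~E. Tarjan. Algorithms for two bottleneck optimization problems. \emph{J. Algorithms}, 9(3):411--417, 1988.

\bibitem{GoT} A.~V. Goldberg and R.~E. Tarjan. A new approach to the maximum-flow problem. \emph{J. ACM}, 35(4):921--940, 1988.

\bibitem{Gorbachev} E.~Gorbachev. Bottleneck paths reduce to deterministic graphical games and a counterexample to a claimed linear-time algorithm. arXiv:2608.04279, 2026.

\bibitem{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.}, 26(3):362--391, 1983.

\bibitem{Tarjan} R.~E. Tarjan. An improved algorithm for hierarchical clustering using strong components. \emph{Inform. Process. Lett.}, 17(1):37--41, 1983.

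\end{thebibliography}
\end{document}
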